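\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[noadjust]{cite}
\newcommand{\e}{\mathsf{E}}
\newcommand{\p}{\mathsf{P}}
\newcommand{\di}{\mathsf{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}

\newtheorem*{cond1}{Condition}
\newtheorem{thm1}{Theorem}
\newtheorem{cor1}{Corollary}
\newtheorem{lm1}{Lemma}

\title{Logarithmic Gaussian approximation for cumulative processes with dependent cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A cumulative process in the sense of Smith \cite{Smith} can be cut at random times into independent identically distributed cycles. In many models cycles are available, but they are not independent. Splitting a Harris chain that has only a multi-step minorization, or a Markov process in continuous time, gives one-dependent cycles \cite{Sigman}. The returns of a hyperbolic dynamical system to a reference set give cycles with dependence of infinite range \cite{Young}. We show that the optimal rate of strong Gaussian approximation persists in both situations.

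For partial sums $S_k$ of centered i.i.d.\ variables with an exponential moment, Koml\'os, Major and Tusn\'ady \cite{KMT} constructed a Wiener process $W$ such that
\begin{equation}\label{kmt}
\p\Bigl(\max_{k\le n}|S_k-\sigma W_k|\ge c\log n+x\Bigr)\le ae^{-bx},\qquad n\ge1,\ x>0 .
\end{equation}
The resulting almost sure rate $O(\log n)$ cannot be improved unless the summands are Gaussian. The multivariate version is due to Zaitsev \cite{Zait}, following work of Einmahl \cite{Ein}. Merlev\`ede and Rio \cite{MerRio} proved \eqref{kmt} for bounded real functionals of geometrically ergodic chains with a one-step minorization. Bashtova and Shashkin \cite{BS} proved it for multivariate cumulative processes whose cycles are i.i.d.\ and have exponential moments, and treated power moments in \cite{BS2}. All these proofs rest on independent summands or cycles.

For dependent cycles the rates known to us are weaker. Pengel and Bierkens \cite{PB} and Banerjee and Vats \cite{BV} use one-dependent cycles of Markov processes and obtain errors of order $t^{1/4}\log t$ at best. For functions of i.i.d.\ sequences, optimal power rates were found in \cite{BLW,KW}. In the same setting, for real-valued summands, Cuny, Dedecker and Merlev\`ede \cite{CDM} obtain $O((\log n)^{1+1/\gamma_1+1/\gamma_2})$ if the dependence decays like $\exp(-cn^{\gamma_1})$ and the tails like $\exp(-cx^{\gamma_2})$. This is $O(\log^2n)$ for bounded summands with exponentially decaying dependence. For hyperbolic maps with exponential return times and real observables, Korepanov \cite{Kor} reached $o(n^\eps)$, and Cuny, Dedecker, Korepanov and Merlev\`ede \cite{CDKM,CDKM2} reached powers of $\log n$ with exponent at least $2$. Gou\"ezel's spectral method \cite{Gou} gives $o(n^{1/4+\eps})$ for vector observables. Good rates for vector observables and for flows are listed as an open problem in \cite{Kor}.

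We prove the inequality of \cite[Theorem 1]{BS} with independence replaced by a weak dependence condition, which holds trivially for i.i.d.\ cycles. Three corollaries follow. The first says that in the theorem of \cite{BS} ``i.i.d.'' may be replaced by ``stationary and $m$-dependent'' with no other change. Such sequences need not be finite-window functions of i.i.d.\ ones \cite{BGM}. The second concerns geometrically ergodic Markov processes in discrete or continuous time, without one-step minorization. The third gives the rate $O(\log t)$ for vector observables of hyperbolic systems, including Axiom A flows. We do not claim that our condition covers all the sequences of \cite{CDM}.

The proof uses no earlier strong approximation theorem. We add independent Gaussian noise to the \emph{partial sums}, so that it does not accumulate. A telescoping argument shows that this noise nevertheless removes all high frequencies from the joint law of the block sums. This gives an estimate of the logarithmic gradient of their joint density, and Langevin diffusions turn the estimate into a coupling. The coupling depends on $x$; duality and Gaussian isoperimetry remove this dependence. Finally, we return from cycles to real time by viewing the Wiener process itself as a cumulative process.

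Several ingredients are borrowed. The dyadic scheme and the gluing of finite horizons come from \cite{KMT}. Analytic Laplace transforms and saddle points are used in the spirit of \cite{Zait}. Smoothing in order to confine attention to small frequencies appears in \cite{Gou}. Driving a Langevin diffusion and an Ornstein--Uhlenbeck process by the same noise is a standard device related to Stein's method, which Chatterjee \cite{Chat} brought into strong approximation.

Let $S=\{S(t),t\ge0\}$ be a separable measurable process in $\R^d$ with $S(0)=0$. We write $|z|$ for the Euclidean norm, $|z|_\infty$ for the maximal norm, and $z\cdot w=\sum z_lw_l$, also for complex vectors.

\begin{cond1}[\textbf{A}]
There are random times $0=T_0<T_1<\dots$ for which the cycles
$$\bigl(T_k-T_{k-1};\ S(T_{k-1}+t)-S(T_{k-1}),\ 0<t\le T_k-T_{k-1}\bigr),\qquad k\ge1,$$
form a strictly stationary sequence.
\end{cond1}

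Our notation is as follows.
\begin{itemize}
\item $\tau_k=T_k-T_{k-1}$, $\ \xi_k=S(T_k)-S(T_{k-1})$;
\item $\eta_k=\sup_{0<t\le\tau_k}|S(T_{k-1}+t)-S(T_{k-1})|$;
\item $\mu=\e\tau_1$, $\ \varkappa=\mu^{-1}\e\xi_1$;
\item $X_k=(\xi_k-\varkappa\tau_k,\ \tau_k-\mu)\in\R^q$, where $q=d+1$, and $Z_k=X_1+\dots+X_k$;
\item $V_i=Z_{(i+1)N}-Z_{iN}$, $i\ge0$, for a given block length $N$.
\end{itemize}

\begin{cond1}[\textbf{B}]
For some $s,K>0$ and all $n$, $\ \e\exp\{s\sum_{k\le n}(\tau_k+\eta_k)\}\le K^n$.
\end{cond1}

For $m$-dependent cycles, H\"older's inequality shows that {\bf(B)} just means that $\tau_1$ and $\eta_1$ have exponential moments. The last condition says that three adjacent blocks interact with each other and with their surroundings only through boundary terms, and that cutting the sequence has a bounded cost.

\begin{cond1}[\textbf{C}]
There are $\delta,K>0$ and a bounded analytic function $\Lambda$ on $\{z\in\mathbb{C}^q:|z|<\delta\}$, real at real points, with $\Lambda(z)=\frac12z\cdot\Gamma z+O(|z|^3)$ for a covariance matrix $\Gamma$, such that the following holds.

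{\bf(C1)} For all $N\ge K$ and $j\ge1$ there is a $\sigma$-algebra $\cG$ such that $\e|V_i-\e(V_i|\cG)|\le Ke^{-\delta N}$ whenever $|i-j|\ge2$, and, on an event in $\cG$ of probability at least $1-Ke^{-\delta N}$,
$$\e\Bigl(\exp\sum_{|i-j|\le1}z_i\cdot V_i\Bigm|\cG\Bigr)=\exp\Bigl\{\sum_{|i-j|\le1}\bigl(\beta_i\cdot z_i+N_i\Lambda(z_i)\bigr)+R(z)\Bigr\}$$
for all complex $z=(z_{j-1},z_j,z_{j+1})$ with $|z_i|<\delta$. Here $\beta_j=0$ and $N_j=N$. The vectors $\beta_{j\pm1}\in\R^q$, the numbers $N_{j\pm1}\in[\delta N,N]$ and the analytic function $R$ are $\cG$-measurable, with $|R|\le K$ and $R(0)=0$.

{\bf(C2)} For any integers $0=n_0<n_1<\dots$ there is, on an extended space, a sequence $\{X_k^*\}$ whose blocks $(X_k^*,\,n_{j-1}<k\le n_j)$ are independent, each distributed as the corresponding block of $\{X_k\}$, and
$$\e\exp\Bigl\{\delta\sum_{k\le n_j}|X_k-X_k^*|\Bigr\}\le K^j,\qquad j\ge1 .$$
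\end{cond1}

For i.i.d.\ centered $X_k$ with an exponential moment, {\bf(C)} holds with $\Lambda(z)=\log\e e^{z\cdot X_1}$, $\cG=\sigma(V_i:|i-j|\ge2)$, $R=0$ and $X^*=X$. We denote by $\sigma^2$ the upper left $d\times d$ block of $\Gamma/\mu$, and by $\sigma$ its nonnegative square root. These matrices may be degenerate.

\section{Main result}

\begin{thm1}\label{main}
Under conditions {\bf(A)}, {\bf(B)} and {\bf(C)}, an extension of the probability space carries a standard $d$-dimensional Wiener process $W$ such that, for some $a,b,c>0$ and all $t\ge1$, $x>0$,
\begin{equation}\label{1}
\p\Bigl(\sup_{u\le t}|S(u)-\varkappa u-\sigma W_u|\ge c\log t+x\Bigr)\le ae^{-bx}.
\end{equation}
\end{thm1}

By the Borel--Cantelli lemma, $S(t)-\varkappa t-\sigma W_t=O(\log t)$ a.s. It also follows from \eqref{1} that $\varkappa=\lim t^{-1}\e S(t)$ and $\sigma^2=\lim t^{-1}\di\,S(t)$.

\begin{proof}
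Below, $c$ and $C$ are positive constants that may change from line to line. They depend only on the law of the process and on the data in the conditions. Call a process $D$, in discrete or continuous time, \emph{logarithmic} if
$$\p\Bigl(\sup_{u\le t}|D(u)|>x\Bigr)\le Ct^Ce^{-cx},\qquad t\ge1,\ x>0 .$$
Sums of logarithmic processes are logarithmic, and \eqref{1} says exactly that $S(u)-\varkappa u-\sigma W_u$ is logarithmic. Couplings will be glued by means of regular conditional distributions.

Most of the work is to approximate $Z$ by a Brownian motion with covariance $\Gamma$. For this we use only the stationarity of $\{X_k\}$, condition {\bf(C)}, and the following consequence of {\bf(B)}:
\begin{equation}\label{crude}
\p\Bigl(\sum_{k\le n}|X_k|>x\Bigr)\le C^ne^{-cx}.
\end{equation}

\begin{lm1}\label{degenerate}
If $v\in\R^q$, $|v|=1$ and $\Gamma v=0$, then $\{v\cdot Z_k\}$ is logarithmic.
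\end{lm1}

\begin{proof}
The modulus of a Laplace transform at $z$ is at most its value at $\mathrm{Re}\,z$. Apply this in {\bf(C1)} with $z_{j\pm1}=0$ and let $N\to\infty$. We get $\mathrm{Re}\,\Lambda(wv)\le\Lambda((\mathrm{Re}\,w)v)$ for small $w\in\mathbb{C}$. If $\Lambda(wv)$ had a nonzero leading term $aw^k$, then $k\ge3$ and $a\cos k\phi\le a\cos^k\phi$ for all $\phi$. This fails at $\phi=2\pi/k$ if $a>0$, and at $\phi=\pi/k$ if $a<0$. So $\Lambda(wv)\equiv0$, and {\bf(C1)} gives
$$\p(|v\cdot Z_N|>x)\le Ce^{-cx}+Ce^{-\delta N}.$$
Use this for $x\le C_1N$ and \eqref{crude} for $x>C_1N$, with $C_1$ large. The result is a bound $Ce^{-cx}$ uniform in $N$, which we sum over $N\le t$.
\end{proof}

We may therefore project onto the range of $\Gamma$ and make a linear change of coordinates; both operations preserve {\bf(C)} and \eqref{crude}. \emph{Up to the end of Lemma \ref{infinite} we assume $\Gamma=I_q$.}

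Let $\chi_0:\R\to[0,1]$ be smooth and even, equal to $1$ on $[-\rho,\rho]$ and to $0$ outside $[-2\rho,2\rho]$. For a vector $\theta$ of any dimension put $\chi(\theta)=\prod_l\chi_0(\theta_l)$. The number $\rho$ is chosen in the next lemma.

\begin{lm1}\label{saddle}
Let $\psi$ be analytic on $\{z\in\mathbb{C}^k:|z|<\delta\}$ and real at real points, with $\psi(0)=0$, $\nabla\psi(0)=0$, $|\psi|\le K_1N$ and $\psi''(0)\ge NI_k/K_1$. Put
$$f(x)=(2\pi)^{-k}\int\chi(\theta)e^{\psi(\ii\theta)-\ii\theta\cdot x}\,d\theta .$$
If $\rho$ is small enough in terms of $k,\delta,K_1$, there are $\eps,c,C>0$, depending only on $k,\delta,K_1,\rho$, such that for $N\ge C$:

{\rm(a)} $|e^{\psi(\ii\theta)}|\le e^{-cN|\theta|^2}$ if $|\theta|_\infty\le3\rho$;

{\rm(b)} $|f(x)|+|\nabla f(x)|\le C\exp\{-c\min(|x|^2/N,N)\}$ for all $x$;

{\rm(c)} if $|x|\le\eps N$, then $f(x)>0$ and there is $h\in\R^k$ with
$$\nabla\psi(h)=x,\qquad|h|\le C|x|/N,\qquad|\nabla f(x)+hf(x)|\le Cf(x)/N .$$
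\end{lm1}

\begin{proof}
By Cauchy's estimates, the derivatives of $\psi$ of order at most three are $O(N)$ for $|z|\le\delta/2$. Hence, for small $\rho$ and real $|h|\le\rho$, $|\theta|_\infty\le3\rho$, we have $cNI_k\le\psi''(h)\le CNI_k$ and
\begin{equation}\label{taylor}
\begin{gathered}
\psi(h+\ii\theta)=\psi(h)+\ii\theta\cdot\nabla\psi(h)-\tfrac12\theta\cdot\psi''(h)\theta+O(N|\theta|^3),\\
\mathrm{Re}\,\psi(h+\ii\theta)\le\psi(h)-cN|\theta|^2 .
\end{gathered}
\end{equation}
This proves (a). It also shows that restricting the integral to $Q=[-\rho,\rho]^k$ causes an error $O(e^{-c_0N})$, with $c_0>0$ fixed.

Suppose $|h|\le\rho$ and $\psi(h)\le h\cdot x$. By convexity $\psi(th)\le th\cdot x$ for $0\le t\le1$. So $|e^{\psi(z)-z\cdot x}|\le e^{-c_0N}$ on the lateral surface $\{th+\ii\theta:0\le t\le1,\ \theta\in\partial Q\}$. Shifting the contour from $\ii Q$ to $h+\ii Q$ gives
\begin{equation}\label{shift}
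f(x)=\frac{e^{\psi(h)-h\cdot x}}{(2\pi)^k}\int_Qe^{\psi(h+\ii\theta)-\psi(h)-\ii\theta\cdot x}\,d\theta+O(e^{-c_0N}).
\end{equation}
The same formula holds for $\nabla f$, with the extra factor $-(h+\ii\theta)$ in the integral. The choice $h=c_1x/\max(N,|x|)$, with $c_1$ small, yields (b).

For (c), let $h$ minimize $\psi(h)-h\cdot x$ over $|h|\le\rho$. Then $cN|h|^2\le\psi(h)\le h\cdot x$, so $|h|\le C|x|/N$. For small $\eps$ the minimum is interior and $\nabla\psi(h)=x$. By \eqref{taylor}, the integrand in \eqref{shift} equals
$$e^{-\theta\cdot\psi''(h)\theta/2}+O\bigl(N|\theta|^3e^{-cN|\theta|^2}\bigr).$$
The first term has an integral of exact order $N^{-k/2}$, and the second contributes $O(N^{-(k+1)/2})$. After multiplication by $\theta$, the first term integrates to zero and the second to $O(N^{-k/2-1})$. Finally, $e^{\psi(h)-h\cdot x}\ge e^{-C\eps^2N}$, so for small $\eps$ the additive errors $O(e^{-c_0N})$ are absorbed. Since $f$ is real, (c) follows.
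\end{proof}

Let $n,L,N$ be powers of two with
\begin{equation}\label{range}
L_0+\log n\le L\le N\le n,
\end{equation}
where $L_0$ is a large constant. Call a quantity \emph{negligible} if it is at most $Cn^Ce^{-cL}$. We write $\|\cdot\|_1$ for both the $L^1$ norm and the total variation norm. Splitting the integral at $|x|=e^{c'L}$, with $c'$ small, shows that for functions $g$ on $\R^k$, $k\le3q$,
\begin{equation}\label{supL1}
\sup|g|\le Ce^{-cL}\ \text{ and }\ \int|x||g(x)|\,dx\le Cn^C\quad\Longrightarrow\quad\|g\|_1\text{ is negligible}.
\end{equation}

Put $r=n/N$. Let $\zeta_1,\dots,\zeta_r$ be i.i.d.\ $\mathcal N(0,LI_q)$ vectors independent of everything else, let $\zeta_0=0$, and set
$$Y_i=V_i+\zeta_i-\zeta_{i-1},\qquad1\le i\le r .$$
The vector $Y=(Y_1,\dots,Y_r)$ has a smooth positive density $p$. Indeed, its law is a convolution with a Gaussian law whose inverse covariance has norm at most $n^2$. For the same reason the second derivatives of $p$ have $L^1$ norms at most $Cn^C$, and $\e|\nabla\log p(Y)|^2\le Cn^C$.

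Fix $j\in[1,r]$, put $J=\{j-1,j,j+1\}\cap[1,r]$, and take $\cG$ from {\bf(C1)}. Let $p^{(j)}$ be the density obtained in place of $p$ when every $V_i$, $i\notin J$, is replaced by $\e(V_i|\cG)$. Its second derivatives obey the same bound. Comparing shifts of the Gaussian law, we see that $\|p-p^{(j)}\|_1$ is negligible.

Condition on $\cH=\cG\vee\sigma(\zeta_i:i\ne j-1,j)$. The modified coordinates outside $J$ are then fixed. On the event from {\bf(C1)}, which we call \emph{good}, the vector $Y_J=(Y_i)_{i\in J}$ has the conditional log-Laplace transform
\begin{equation}\label{Psi}
\Psi(z)=\sum_{i\in J}\bigl(\beta_i'\cdot z_i+N_i\Lambda(z_i)\bigr)+R(z)+\frac L2\sum_{i=\max(1,j-1)}^{j}(z_i-z_{i+1})\cdot(z_i-z_{i+1}).
\end{equation}
Here $z_i=0$ for $i\notin J$, the $\beta'_i$ are $\cH$-measurable, and $\beta_j'=0$. Let $\bar y=\nabla\Psi(0)$, and note that $|\bar y_j|\le C$. Since $L_0\le L\le N$, the function $\psi(z)=\Psi(z)-\bar y\cdot z$ satisfies the assumptions of Lemma \ref{saddle} with a nonrandom constant $K_1$. We fix $\rho$ accordingly, the same for all $k\le3q$.

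Let $\cK_j$ be the convolution, in the variable $y_j\in\R^q$, with the Schwartz function whose Fourier transform is $\chi$. These operators commute, and their norms on $L^1$ are at most $C$. Let $\cK_{r+1}$ be the identity.

\begin{lm1}\label{cutoff}
For every $j\le r$ the norm $\|p-\cK_jp\|_1$ is negligible.
\end{lm1}

\begin{proof}
We have $p-\cK_jp=\sum_{i=j}^r(\cK_{i+1}-\cK_i)p$. It is thus enough to show that $\|(\cK_j-\cK_{j+1})p^{(j)}\|_1$ is negligible for each $j$.

Condition on $\cH$. The complement of the good event contributes at most $Ce^{-\delta N}$. On the good event, apply $\cK_j-\cK_{j+1}$ to the conditional law of $Y_J-\bar y$. We get a signed measure with Fourier transform
$$\bigl(\chi(\theta_j)-\chi(\theta_{j+1})\bigr)\varphi(\theta),$$
where $\varphi$ is the conditional characteristic function and $\theta_{r+1}=0$. The noise gives, for all $\theta$,
$$|\varphi(\theta)|\le\exp\Bigl\{-\frac L2\sum_{i=\max(1,j-1)}^j|\theta_i-\theta_{i+1}|^2\Bigr\}.$$
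Where $\chi(\theta_j)\ne\chi(\theta_{j+1})$, the smaller of $|\theta_j|_\infty,|\theta_{j+1}|_\infty$ is at most $2\rho$ and the larger is at least $\rho$. Consider first the part of this region where one of the differences in the last sum has maximal norm greater than $\rho/2$. The integral of $|\varphi|$ over it is at most $Ce^{-cL}$. In the remaining part, $|\theta|_\infty\le3\rho$ and $|\theta_j|_\infty\ge\rho/2$, so $|\varphi|\le e^{-cN}$ by Lemma \ref{saddle}(a).

The signed measure therefore has a density bounded by $Ce^{-cL}$. Its first absolute moment is at most $C(1+\e(|Y_J-\bar y|\,|\,\cH))\le C\sqrt N$. Now apply \eqref{supL1} and average over $\cH$.
\end{proof}

Set $\lambda_N=1+L^{3/2}N^{-1/2}$. By \eqref{range},
\begin{equation}\label{lambda}
L^2/N\le\lambda_N\le2L,\qquad\sum_{N=L,2L,4L,\dots,n}\lambda_N\le CL .
\end{equation}
Let $\nabla_j$ denote the gradient in the $j$th variable.

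\begin{lm1}\label{score}
There are functions $e_j\ge0$, with $\e\,e_j(Y)$ negligible, such that
$$|y_j+N\nabla_j\log p(y)|\le b(y_j)+e_j(y),\qquad b(y_j):=C\bigl(\lambda_N+\min(|y_j|^2/N,L)\bigr).$$
\end{lm1}

\begin{proof}
Put $\tilde p=(\prod_{i\in J}\cK_i)p^{(j)}$. By Lemma \ref{cutoff}, $\|p-\tilde p\|_1$ is negligible. So is $\|\nabla_jp-\nabla_j\tilde p\|_1$, because for any partial derivative $\partial$ and any $t>0$ Taylor's formula gives $\|\partial g\|_1\le2t^{-1}\|g\|_1+t\|\partial^2g\|_1$.

The measure $\tilde p(y)\,dy$ is an average over $\cH$ of signed measures. On the good event, each of them is the product of a point mass in the coordinates outside $J$ and of $f(y_J-\bar y)\,dy_J$, with $f$ as in Lemma \ref{saddle}. The measure $\nabla_j\tilde p(y)\,dy$ is the same average with $\nabla_jf$ in place of $f$. In both averages retain only the good event and the zone
$$|y_J-\bar y|\le\eps\sqrt{NL}.$$
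By Lemma \ref{saddle}(c) this gives a nonnegative measure $\nu$ and a vector measure $\nu'$. The discarded parts have negligible variation, by {\bf(C1)}, Lemma \ref{saddle}(b) and \eqref{supL1}. Hence $\|p-\nu\|_1$ and $\|\nabla_jp-\nu'\|_1$ are negligible.

In the retained zone the saddle point satisfies $\nabla\Psi(h)=y_J$ and $|h|\le C\eps\sqrt{L/N}$. By \eqref{Psi}, the $j$th component of this equation reads
$$y_j=Nh_j+O\bigl(1+L|h|+N|h_j|^2\bigr)=Nh_j+O\bigl(\lambda_N+N|h_j|^2\bigr).$$
The uncontrolled quantities $\beta'_{j\pm1}$ do not enter it. Decreasing $\eps$ if necessary, we obtain $N|h_j|\le2|y_j|+C\lambda_N$. Thus $N|h_j|^2\le C(|y_j|^2/N+\lambda_N)$. We also have $N|h_j|^2\le CL$. Together with Lemma \ref{saddle}(c), this gives $|y_jf+N\nabla_jf|\le b(y_j)f$ in the zone. After averaging,
$$|y_j\nu+N\nu'|\le b(y_j)\nu\quad\text{as measures}.$$

Let $e_j=(|y_j+N\nabla_j\log p|-b(y_j))_+$. The measure $\nu$ is carried by a set $\{|y_j|\le CN\}$, and the last display implies
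$$\int_{|y_j|\le CN}e_jp\,dy\le N\|\nabla_jp-\nu'\|_1+CN\|p-\nu\|_1 .$$
The complementary set has probability at most $\|p-\nu\|_1$. Its contribution is negligible by the Cauchy--Schwarz inequality, since $\e\,e_j(Y)^2\le Cn^C$.
\end{proof}

To turn this estimate into a coupling we use a standard construction. Let $g$ be a smooth positive probability density on a Euclidean space, such that $\phi(a)=a+\nabla\log g(a)$ is $g$-integrable. The diffusion $dA=\nabla\log g(A)\,dt+\sqrt2\,dB$ does not explode and leaves $g$ invariant, since a complete weighted manifold of finite volume is stochastically complete \cite[Ch.~11]{Grig}. Take its stationary version on the whole time axis, and put $G(t)=\sqrt2\int_{-\infty}^te^{u-t}\,dB_u$. The coordinates of $G$ are independent stationary Ornstein--Uhlenbeck processes with standard normal marginals. Variation of constants gives
\begin{equation}\label{langevin}
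A(t)-G(t)=\int_{-\infty}^te^{u-t}\phi(A(u))\,du .
\end{equation}

\begin{lm1}\label{dyadic}
Let $n$ be a power of two and $x>0$. There is a coupling of $Z$ with a standard Wiener process $W$ in $\R^q$, depending on $n$ and $x$, such that
$$\p\Bigl(\max_{k\le n}|Z_k-W_k|>x\Bigr)\le Cn^Ce^{-cx}.$$
\end{lm1}

\begin{proof}
For each $L$ allowed by \eqref{range} we shall construct a coupling in which $\max_{k\le n}|Z_k-W_k|\le C_2L$ outside an event of negligible probability. This suffices. If $2C_2(L_0+\log n)\le x\le C_2n$, take $L\in(x/(2C_2),x/C_2]$. For smaller $x$ the assertion is trivial. For larger $x$ it holds in any coupling by \eqref{crude}, provided $C_2$ was taken large enough.

For $k=L,2L,3L,\dots,n$ let $U_k$ be the sum of $Z_k$ and an $\mathcal N(0,LI_q)$ vector, these vectors being independent of each other and of $Z$. Put $U_0=0$. For an interval $I=(a,b]$ write $U(I)=U_b-U_a$, and likewise for other processes. By stationarity, the increments of $U$ over the dyadic intervals of length $N$ have the density $p$ studied above. For a dyadic interval $I\subset(0,n]$ of length $|I|=2N\ge2L$, with halves $I',I''$, put
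$$A_I=\bigl(U(I')-U(I'')\bigr)/\sqrt{|I|}.$$
We add one more index $*$, with $A_*=U_n/\sqrt n$. For it we use the conventions $|*|=N=n$ and $U(*)=0$.

Let $g$ be the conditional density of $(A_I)_{|I|=2N}$ given $(U(I))_{|I|=2N}$. The corresponding function $\phi$ has components
$$\sqrt{|I|}\,\phi_I=\bigl(U(I')+N\nabla_{I'}\log p\bigr)-\bigl(U(I'')+N\nabla_{I''}\log p\bigr).$$
By Lemma \ref{score},
\begin{equation}\label{phi}
\sqrt{|I|}\,|\phi_I|\le C\bigl(\lambda_N+\min(|U(I)|^2/N,L)+\min(|A_I|^2,L)\bigr)+e_I,
\end{equation}
where $e_I\ge0$ has negligible mean. The same holds for $I=*$, with $g$ the density of $A_*$; this is the case $r=1$ of the lemma.

We now generate $U$ level by level, starting from $A_*$. At each level, given everything generated earlier, run the stationary diffusion for the conditional density $g$, and use its value at time $0$ as the new coefficients. Then $U$ has the correct law, so we can attach $Z$ to it. The conditional law of the driving Brownian motion does not depend on the earlier levels. Hence all the processes $G_I(\cdot)$ are i.i.d. By the L\'evy construction, there is a Wiener process $W$ on $[0,n]$ with
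$$W_n=\sqrt n\,G_*(0),\qquad W(I')-W(I'')=\sqrt{|I|}\,G_I(0).$$

Put $\Delta_I(t)=\sqrt{|I|}\,(A_I(t)-G_I(t))$. By \eqref{langevin}, \eqref{phi} and stationarity, $|\Delta_I(t)|\le CL+E_I(t)$, where $E_I(t)\ge0$ has a negligible mean not depending on $t$. Considering the cases $E_I(t)\le L$ and $E_I(t)>L$, we deduce
$$\min(|A_I(t)|^2,L)\le2|G_I(t)|^2+CL^2/N+E_I(t).$$
Insert this into \eqref{phi} and use \eqref{langevin} again. There are at most $n$ indices. So by Markov's inequality, outside an event of negligible probability, all $\Delta_I=\Delta_I(0)$ satisfy
\begin{equation}\label{Delta}
|\Delta_I|\le CL,\qquad|\Delta_I|\le C\bigl(\lambda_N+|U(I)|^2/N+Q_I\bigr),
\end{equation}
where $Q_I=\int_{-\infty}^0e^u|G_I(u)|^2\,du$.

Assume \eqref{Delta} and let $D=U-W$ on the grid. Then $D_n=\Delta_*$, and the increments of $D$ over the halves of $I$ are $(D(I)\pm\Delta_I)/2$. By induction $|D(I)|\le CL$ for all dyadic intervals $I$ under consideration. Thus, by \eqref{lambda},
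$$|U(I)|^2/N\le4|w_I|^2+C\lambda_N,\qquad w_I:=W(I)/\sqrt{|I|}.$$
On the halves of $I$ the values of $w$ are $(w_I\pm G_I(0))/\sqrt2$, and $w_{(0,n]}=G_*(0)$. Along the chain of intervals containing a grid point $k$, the sequence $|w_I|$ is therefore dominated by the convolution of $|G_I(0)|$ with a summable geometric sequence. It follows that $\sum_{I\ni k}|w_I|^2\le C\sum'|G_I(0)|^2$, where $\sum'$ extends over $I\ni k$ and $I=*$.

The value of $D$ at the midpoint of $I$ is the mean of its values at the endpoints plus $\Delta_I/2$. Consequently $|D_k|\le\sum'|\Delta_I|$, and \eqref{lambda} and \eqref{Delta} give
$$|D_k|\le CL+C{\sum}'\bigl(|G_I(0)|^2+Q_I\bigr).$$
The last sum has at most $1+\log_2n$ i.i.d.\ terms. Their law is fixed and has an exponential moment, by Jensen's inequality. So the probability that this sum exceeds $L$ for some grid point $k$ is negligible.

Finally, by \eqref{crude} and Gaussian tail bounds, the following quantities are all at most $CL$ outside an event of negligible probability: the differences $|U_k-Z_k|$, and the oscillations of $Z$ and $W$ between adjacent grid points.
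\end{proof}

We next obtain one coupling that serves all $x$.

\begin{lm1}\label{duality}
For every power of two $n$ there is a coupling with
$$\e\exp\Bigl\{c\max_{k\le n}|Z_k-W_k|\Bigr\}\le Cn^C .$$
\end{lm1}

\begin{proof}
Regard $Z$ and $W$ as vectors in $(\R^q)^n$ with the norm $\|y\|=\max_k|y_k|$. Let $F^x$ be the closed $x$-neighbourhood of a closed set $F$. Lemma \ref{dyadic} gives, with $M=Cn^C\ge1$ and a fixed $c_1>0$,
\begin{equation}\label{prokhorov}
\p(Z\in F)\le\p(W\in F^x)+Me^{-c_1x},\qquad x>0 .
\end{equation}
The vector $W$ is a $\sqrt n$-Lipschitz image of a standard Gaussian vector. So the Gaussian isoperimetric inequality \cite{Ledoux} gives
$$\Phi^{-1}(\p(W\in F^{x+1}))\ge\Phi^{-1}(\p(W\in F^x))+n^{-1/2},$$
where $\Phi$ is the normal distribution function.

For $u\in(0,1)$ put $\bar u=\min(u,1-u)$. Since $\Phi'\ge c\min(\Phi,1-\Phi)$, there is an absolute constant $c_2\in(0,1)$ with
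$$\Phi\bigl(\Phi^{-1}(u)-n^{-1/2}\bigr)\le u-c_2\bar un^{-1/2}.$$
Take $x(u)=c_1^{-1}\log(M\sqrt n/(c_2\bar u))$ in \eqref{prokhorov}. The last three displays show that
\begin{equation}\label{sets}
\p(Z\in F)\ge u\quad\Longrightarrow\quad\p(W\in F^{x(u)+1})\ge u .
\end{equation}

Let $b=c_1/2$. By Kantorovich duality \cite[Theorem 1.3]{Vil}, the minimum of $\e e^{b\|Z-W\|}$ over all couplings is attained. It equals the supremum of $\e f(Z)-\e g(W)$ over bounded continuous $f,g$ satisfying $f(y)-g(y')\le e^{b\|y-y'\|}$. For such a pair let $f^*(u)=\sup\{v:\p(f(Z)\ge v)\ge u\}$, and define $g^*$ similarly from $g(W)$. Apply \eqref{sets} to $F=\{f\ge f^*(u)\}$. We get $g^*(u)\ge f^*(u)-e^{b(x(u)+1)}$, whence
$$\e f(Z)-\e g(W)=\int_0^1(f^*-g^*)\,du\le e^b\int_0^1\Bigl(\frac{M\sqrt n}{c_2\bar u}\Bigr)^{1/2}du\le Cn^C .$$
\end{proof}

\begin{lm1}\label{infinite}
There is a coupling in which $\{Z_k-W_k,\ k\ge0\}$ is logarithmic.
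\end{lm1}

\begin{proof}
Apply {\bf(C2)} with $n_j-n_{j-1}=2^{2^j}$. Couple each block of $X^*$ with a piece of a Wiener process by Lemma \ref{duality}, independently for different blocks, and concatenate the pieces. Independence, {\bf(C2)} and the Cauchy--Schwarz inequality give
$$\e\exp\Bigl\{c\max_{k\le n_j}|Z_k-W_k|\Bigr\}\le C^j\prod_{i\le j}2^{C2^i}\le2^{C'2^j}.$$
If $j\ge1$ is the least index with $n_j\ge t$, then $2^{2^j}\le4t^2$. Markov's inequality finishes the proof.
\end{proof}

We return to the original coordinates. By Lemmas \ref{degenerate} and \ref{infinite}, $Z$ differs by a logarithmic process from a Brownian motion with covariance $\Gamma$. It remains to change time.

Let $B=(B',B'')$ be a Brownian motion in $\R^d\times\R$ with covariance $\Gamma/\mu$. Define
$$T_k'=\inf\{t\ge0:t-B''(t)=k\mu\},\qquad Z_k'=B(T_k')=\bigl(B'(T_k'),\,T_k'-k\mu\bigr).$$
By the strong Markov property, $Z'$ has i.i.d.\ steps. They have an exponential moment, because $\p(T_1'>x)\le\p(B''(x)>x-\mu)\le Ce^{-cx}$ and $\p(\sup_{u\le x}|B(u)|>x)\le Ce^{-cx}$. Wald's identities give $\e Z_1'=0$, $\e T_1'=\mu$ and $\di\,Z_1'=\Gamma$. Thus what we have proved applies to $Z'$, with the same $\Gamma$. Gluing the two couplings along their common Brownian motion, we may assume that $Z-Z'$ is logarithmic. Enlarging the space, we can write $B'=\sigma W$, where $W$ now denotes a standard Wiener process in $\R^d$.

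Let $t,x\ge1$ and $n=\lceil2(t+x)/\mu\rceil$. The Gaussian approximation of $Z$ gives
$$\p(T_n\le t)\le\p(|Z_n|\ge n\mu/2)\le Cn^Ce^{-cn}.$$
Covering the time axis by intervals of length $x$, we also have
\begin{equation}\label{osc}
\p\bigl(\sup\{|W_u-W_v|:\ u\le t,\ |u-v|\le2x\}>x\bigr)\le Cte^{-cx}.
\end{equation}
So, outside an event of probability at most $Ct^Ce^{-cx}$, we have $T_n>t$, the supremum in \eqref{osc} is at most $x$, and $\tau_k,\eta_k,|Z_k-Z_k'|\le x$ for all $k\le n$. For $u\le t$ choose $k<n$ with $T_k\le u<T_{k+1}$. Since $Z_k=(S(T_k)-\varkappa T_k,\,T_k-k\mu)$, we get $|T_k'-u|\le2x$ and
$$|S(u)-\varkappa u-\sigma W_u|\le\eta_{k+1}+|\varkappa|\tau_{k+1}+|Z_k-Z_k'|+|\sigma(W_{T_k'}-W_u)|\le Cx .$$
This proves the theorem.
\end{proof}

Before passing to the corollaries, we note that an initial delay does not affect the result. No independence is required here.

\begin{lm1}\label{delay}
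Let $S^*$ satisfy \eqref{1}, and suppose that
$$S(A+u)-S(A)=S^*(A^*+u)-S^*(A^*),\qquad u\ge0,$$
where the nonnegative variables $A$, $A^*$ and $\sup_{u\le A}|S(u)|$ have exponential moments. Then $S$ satisfies \eqref{1} with the same $\varkappa,\sigma,W$.
\end{lm1}

\begin{proof}
Let $D(u)=S(u)-\varkappa u-\sigma W_u$, and define $D^*$ likewise. For $u\ge A$ and $v=u-A+A^*$,
$$D(u)=S(A)-\varkappa A+D^*(v)-D^*(A^*)+\sigma(W_v-W_u-W_{A^*}).$$
Outside an event of probability $Ct^Ce^{-cx}$, the three variables in the statement, $\sup_{v\le t+x}|D^*(v)|$ and the supremum in \eqref{osc} are all at most $x$. Then $|D(u)|\le Cx$ for $A\le u\le t$ by the identity above, and for $u<A$ directly.
\end{proof}

The first corollary contains \cite[Theorem 1]{BS} as the case $m=0$. It applies, in particular, to ordinary and to stopped sums of stationary $m$-dependent vectors.

\begin{cor1}\label{mdep}
Suppose that the cycles of $S$ are stationary and $m$-dependent, and that $\e e^{s\tau_1}+\e e^{s\eta_1}<\infty$ for some $s>0$. Then \eqref{1} holds, with
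$$\sigma^2=\frac1\mu\sum_{k=1}^{2m+1}\mathrm{cov}(\xi_{m+1}-\varkappa\tau_{m+1},\ \xi_k-\varkappa\tau_k).$$
\end{cor1}

The proof uses a factorization of the type introduced by Heinrich \cite{Hein}.

\begin{lm1}\label{product}
Let $u_1,u_2,\dots$ be a finite or infinite one-dependent sequence of complex variables with $\e|u_k|^2\le\eps^2$, where $\eps=1/40$. Put $F_k=\e\prod_{i\le k}(1+u_i)$, $F_0=1$. Then the ratios $t_k=F_k/F_{k-1}$ are well defined and $|t_k-1|\le1/2$. If $\{u_k'\}$ is another such sequence, and the $l$ consecutive terms ending with $u_k$ have the same joint law as the $l$ consecutive terms ending with $u'_{k'}$, then $|t_k-t'_{k'}|\le2^{-l}$.
\end{lm1}

\begin{proof}
Let $w_{k,i}=\e(u_{k-i+1}\cdots u_k)$. Separating even and odd indices and using the Cauchy--Schwarz inequality, we get $|w_{k,i}|\le\eps^i$. Expand the product defining $F_k$, and sort the terms by the length of the run of consecutive factors ending with $u_k$. With $F_{-1}=t_0=1$, this gives
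$$F_k=F_{k-1}+\sum_{i=1}^kw_{k,i}F_{k-i-1},\qquad t_k=1+\sum_{i=1}^k\frac{w_{k,i}}{t_{k-1}\cdots t_{k-i}}.$$
By induction, $|t_k-1|\le\sum_{i\ge1}(2\eps)^i\le1/2$. The second claim is trivial for $l=0$. For $i\le l$ the weights of the two sequences coincide, so induction on $l$ gives
$$|t_k-t'_{k'}|\le\sum_{i\le l}\eps^i2^{i+1}\sum_{v=1}^i2^{v-l}+2\sum_{i>l}(2\eps)^i\le\frac49\,2^{-l}+\frac2{19}\,20^{-l}\le2^{-l}.$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{mdep}]
Merging groups of $\max(m,1)$ consecutive cycles, we may assume $m=1$. This changes neither $\varkappa$ nor the stated $\sigma^2$. Only {\bf(C)} needs checking. Choose $s$ with $M=\e e^{s|X_1|}<\infty$. Then choose $\delta$ so that $\e|e^{z\cdot X}-1|^2\le40^{-2}$ whenever $|z|<\delta$ and $\e e^{s|X|}\le2M$.

Apply Lemma \ref{product} to $u_k=e^{z\cdot X_k}-1$. By stationarity, the analytic functions $t_k(z)$ converge to a limit $\lambda(z)$, and $|t_k-\lambda|\le2^{-k}$. Put $\Lambda=\log\lambda$. Then $\log\e e^{z\cdot Z_n}=n\Lambda(z)+O(1)$ uniformly. By Cauchy's estimates, $\nabla\Lambda(0)=0$ and $\Gamma=\lim n^{-1}\di\,Z_n$. This gives the formula for $\sigma^2$.

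To check {\bf(C1)}, let $\cF_k=\sigma(X_i,i\le k)$, $\cF^k=\sigma(X_i,i\ge k)$, $a_0=(j-1)N$ and $b_0=(j+2)N$. Define
\begin{align*}
\alpha&=\min\{k\ge a_0:\ \e(e^{s|X_{k+1}|}|\cF_k)\le2M\},\\
\alpha'&=\max\{k\le b_0+1:\ \e(e^{s|X_{k-1}|}|\cF^k)\le2M\}.
\end{align*}
Each search is stopped after $[N/2]$ steps if it has not succeeded. Since $X_{k+1}$ is independent of $\cF_{k-1}$, Markov's inequality shows that step $k$ of the first search fails with conditional probability at most $1/2$ given $\cF_{k-1}$. The second search is symmetric. Hence both succeed with probability at least $1-C2^{-N/2}$.

Let $\cG$ be the $\sigma$-algebra that contains the events $\{\alpha=a,\alpha'=b\}$ and coincides with $\cF_a\vee\cF^b$ on each of them. All $V_i$ with $|i-j|\ge2$ are $\cG$-measurable. Suppose that both searches succeed, with $\alpha=a$ and $\alpha'=b$. The conditional law of $X_{a+1},\dots,X_{b-1}$ then has three properties.
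\begin{itemize}
\item It is one-dependent. Indeed, two independent $\sigma$-algebras $\cF_k$ and $\cF^{k+2}$ remain independent after conditioning on a sub-$\sigma$-algebra of each.
\item The vector $(X_{a+2},\dots,X_{b-2})$ keeps its unconditional law, being independent of $\cF_a\vee\cF^b$.
\item The conditional means of $e^{s|X_{a+1}|}$ and $e^{s|X_{b-1}|}$ are at most $2M$. This holds because $\cF^b$ is independent of $\cF_{a+1}$, and $\cF_a$ of $\cF^{b-1}$.
\end{itemize}
Apply Lemma \ref{product} under this law to $u_k=e^{z(k)\cdot X_k}-1$, $a<k<b$, where $z(k)=z_i$ on the block of $V_i$. The ratio at place $k$ differs from $\lambda(z(k))$ by at most $C2^{-l}$, where $l$ is the distance from $k$ to $\{a,jN,(j+1)N,b\}$. Summing the logarithms of the ratios gives {\bf(C1)}. Here $N_{j\pm1}\ge N/2$, and $\beta_{j\pm1}$ are the sums of the revealed terms of the two outer blocks.

For {\bf(C2)}, put $X_k^*=X_k$ if $k\notin\{n_1,n_2,\dots\}$. The shortened blocks $(X_k,\,n_{j-1}<k<n_j)$ are independent. Draw each $X^*_{n_j}$ from the conditional law of $X_{n_j}$ given its shortened block, using independent randomizations. The sum in {\bf(C2)} is at most $\sum_{i\le j}(|X_{n_i}|+|X^*_{n_i}|)$. Its terms fall into three families of independent variables, and H\"older's inequality gives the required bound.
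\end{proof}

Next, let $\Theta$ be a homogeneous Markov process on a Polish space. Time is either continuous, with c\`adl\`ag paths, or discrete, in which case we put $\Theta_u=\Theta_{[u]}$. Let $f$ be a Borel function with values in $\R^d$. We assume that there are a time $h>0$, a finite Borel function $\cV\ge1$, a Borel set $D$ on which $\cV$ is bounded, a probability measure $\nu$, and constants $s,K>0$ and $\eps,\lambda\in(0,1)$ such that
\begin{equation}\label{drift}
\begin{gathered}
\e_y\Bigl[\cV(\Theta_h)\exp\Bigl\{s\int_0^h|f(\Theta_u)|\,du\Bigr\}\Bigr]\le\lambda\cV(y)+K\,I\{y\in D\}\quad\text{for all }y,\\
\p_y(\Theta_h\in\cdot)\ge\eps\nu(\cdot)\quad\text{for }y\in D .
\end{gathered}
\end{equation}
For bounded $f$ one can take $s$ small, and these become the usual drift and minorization conditions for a skeleton chain. They then hold, with $h$ large and $D$ a sublevel set of $\cV$, for every irreducible aperiodic chain with a finite geometric drift function \cite[Ch.~15]{MT}.

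\begin{cor1}\label{markov}
If \eqref{drift} holds and $\e\cV(\Theta_0)<\infty$, then $S(t)=\int_0^tf(\Theta_u)\,du$ satisfies \eqref{1}, with $\varkappa$ and $\sigma$ not depending on the initial law.
\end{cor1}

\begin{proof}
We use the standard splitting construction \cite{MT,Sigman}. Whenever $\Theta_{kh}\in D$, toss a coin with success probability $\eps$. Draw $\Theta_{(k+1)h}$ from $\nu$ after a success, and from the residual kernel after a failure. Outside $D$ use the original kernel. Fill in the path on $[kh,(k+1)h]$ from its conditional law given the endpoints.

Let $\widehat T_0<\widehat T_1<\dots$ be the times of the draws from $\nu$. The split process after $\widehat T_i$ has a law not depending on $i$ or on $\Theta_0$, and it is independent of the history up to $\widehat T_i-h$. The cycles between these times are therefore stationary and one-dependent.

Put $J(t)=\int_0^t(1+|f(\Theta_u)|)\,du$, and choose $s_1\in(0,s]$ with $\lambda e^{s_1h}\le1$. Let $v_1<v_2<\dots$ be the times $kh$ at which $\Theta_{kh}\in D$. The sequence $\cV(\Theta_{kh})e^{s_1J(kh)}$ stopped at $v_1$ is a supermartingale, so $\e_ye^{s_1J(v_1)}\le\cV(y)$. By \eqref{drift} and the Markov property, $\e e^{s_1J(v_{n+1})}\le C^n\e\cV(\Theta_0)$. If the first success occurs at $v_n$, then $\widehat T_0\le v_{n+1}$. For small $\gamma>0$, H\"older's inequality gives
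$$\e e^{\gamma s_1J(\widehat T_0)}\le\sum_{n\ge1}(1-\eps)^{(n-1)(1-\gamma)}\bigl(C^n\e\cV(\Theta_0)\bigr)^\gamma<\infty .$$
Since \eqref{drift} implies $\int\cV\,d\nu<\infty$, the same estimate applies to a cycle. Now apply Corollary \ref{mdep} to $S(\widehat T_0+t)-S(\widehat T_0)$, and then Lemma \ref{delay}.
\end{proof}

The last corollary concerns dependence of infinite range. Let $\vartheta$ be a one-sided topological Markov shift on sequences $\omega=(\omega_1,\omega_2,\dots)$ over a finite or countable alphabet. Let $\p$ be an invariant probability that charges all nonempty cylinders. Fix $\gamma\in(0,1)$, and let the distance between two sequences be $\gamma^l$, where $l$ is the length of their common initial word. Write $\|u\|$ for the sum of the supremum norm and the Lipschitz constant of $u$.

Let $\cP$ be the transfer operator, defined by $\e(v\,\cP u)=\e(u\cdot v\circ\vartheta)$. For a word $w$ of length $n$, with cylinder $[w]$, put $g_w=\cP^nI_{[w]}$. Then $\cP^nu(\omega)=\sum_wg_w(\omega)u(w\omega)$. We assume that
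\begin{equation}\label{GM}
\|g_w\|\le C\,\p([w]),\qquad\|\cP^nu-\e u\|\le Ce^{-cn}\|u\| .
\end{equation}
These are standard properties of equilibrium states of H\"older potentials on mixing subshifts of finite type \cite{PP}, and of full-branch Gibbs--Markov maps \cite{AD}.

\begin{cor1}\label{gibbs}
Assume \eqref{GM}, and let the $k$th cycle of $S$ be a fixed function of $\vartheta^{k-1}\omega$. Suppose that on each one-letter cylinder $[a]$ we have $\tau_1+\eta_1\le H(a)$, and $(\tau_1,\xi_1)$ is Lipschitz with constant $H(a)$, where $\e e^{sH(\omega_1)}<\infty$ for some $s>0$. Then $S$ satisfies \eqref{1}. So does $S(U+t)-S(U)$, if $\omega$ has density $\tau_1/\mu$ with respect to $\p$ and $U$ is any random variable with $0\le U\le\tau_1$.
\end{cor1}

\begin{proof}
Write $X_k=F(\vartheta^{k-1}\omega)$. Replacing $H$ by $C(1+H)$ and decreasing $s$, we may assume that $H(a)$ bounds $|F|$ and the Lipschitz constant of $F$ on $[a]$. Given $\omega_1\dots\omega_n=w$, the sequence $\vartheta^n\omega$ has density $u_w=g_w/\p([w])$, and $\|u_w\|\le C$. Hence
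\begin{equation}\label{H}
\e\bigl(e^{tH(\omega_{n+1})}\bigm|\omega_1,\dots,\omega_n\bigr)\le1+C\,\e\bigl(e^{tH(\omega_1)}-1\bigr)\le e^{Ct},\qquad0\le t\le s .
\end{equation}
This proves {\bf(B)}.

Put $\cP_zu=\cP(e^{z\cdot F}u)$. The term of degree $k$ in the power series of $\cP_z$ has operator norm at most $C\sum_a\p([a])(C|z|H(a))^k/k!$. So $\cP_z$ is analytic near $0$. By \eqref{GM} and the perturbation theory of a simple isolated eigenvalue, uniformly for small $z$,
\begin{equation}\label{pert}
\|e^{-n\Lambda(z)}\cP_z^nu-\e u\|\le C(|z|+e^{-cn})\|u\|,
\end{equation}
where $\Lambda$ is analytic and $\Lambda(0)=0$. Since $\e e^{z\cdot Z_n}=\e\cP_z^n1$, we see as before that $\Lambda$ is real at real points, $\nabla\Lambda(0)=0$ and $\Gamma=\lim n^{-1}\di\,Z_n$.

To check {\bf(C1)}, let again $a_0=(j-1)N$ and $b_0=(j+2)N$. Let $\alpha$ be the first integer $l\in[a_0+N/4,\,a_0+N/2]$ with
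$$\sum_{a_0<k\le l}H(\omega_k)\gamma^{l-k}\le M .$$
If there is none, put $\alpha=a_0+[N/2]$. In that case, summing over $l$ shows that $\sum_{a_0<k\le a_0+N}H(\omega_k)\ge(1-\gamma)M(N/4-1)$. For a large constant $M$ this has probability at most $Ce^{-cN}$, by \eqref{H}.

Let $\cG$ be generated by the word $w=\omega_1\dots\omega_\alpha$ and by $\vartheta^{b_0}\omega$. For $i\ge j+2$, the sum $V_i$ is $\cG$-measurable. For $i\le j-2$, it differs from a function of $w$ by at most $\sum_{k\le a_0}H(\omega_k)\gamma^{\alpha-k}$, whose mean is at most $C\gamma^{N/4}$. This gives the first requirement of {\bf(C1)}.

If the search succeeds, then $Z_\alpha-Z_{a_0}=\beta_{j-1}+v(\vartheta^\alpha\omega)$, where $\beta_{j-1}$ and the function $v$ depend only on $w$, and $\|v\|\le CM$. (We set $v=0$ on sequences that cannot follow $w$.) With $N_{j-1}=a_0+N-\alpha$, the conditional Laplace transform in {\bf(C1)} equals
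$$e^{\beta_{j-1}\cdot z_{j-1}}\;\frac{\cP_{z_{j+1}}^N\cP_{z_j}^N\cP_{z_{j-1}}^{N_{j-1}}(u_we^{z_{j-1}\cdot v})}{\cP^{2N+N_{j-1}}u_w}\,(\vartheta^{b_0}\omega).$$
By \eqref{pert}, the fraction is $\exp\{\sum_iN_i\Lambda(z_i)\}(1+O(\delta)+O(e^{-cN}))$, where $N_j=N_{j+1}=N$. This proves {\bf(C1)} for small $\delta$ and large $K$.

For {\bf(C2)} we use Goldstein's theorem \cite{Gold}: two random sequences can be coupled so that they agree after a random place $\varrho$, where for every $l$ the probability $\p(\varrho>l)$ is the total variation distance between the laws of their $l$-fold shifts. By \eqref{GM}, for the laws $u\,d\p$ and $\p$ this gives
\begin{equation}\label{couple}
\p(\varrho>l)\le C\|u\|e^{-cl}.
\end{equation}

We construct sequences $\omega^{(1)},\omega^{(2)},\dots$ in turn, with fresh randomness at each step. Put $l=n_j-n_{j-1}$. Given $w=\omega_1\dots\omega_{n_{j-1}}$, take this coupling of $u_w\,d\p$ and $\p$, and retain only the joint law of the first $l$ letters of the two sequences. Use it to draw the first $l$ letters of $\omega^{(j)}$ given $\omega_1,\dots,\omega_{n_j}$. Draw the other letters of $\omega^{(j)}$ from their conditional law under $\p$ given its first $l$ letters.

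Let $\cH_j$ be generated by $\omega_1,\dots,\omega_{n_j}$ and $\omega^{(1)},\dots,\omega^{(j)}$. Given $\cH_{j-1}$, the sequence $\omega^{(j)}$ has law $\p$, and $\vartheta^{n_{j-1}}\omega$ has law $u_w\,d\p$. So the blocks $X^*_{n_{j-1}+k}=F(\vartheta^{k-1}\omega^{(j)})$, $1\le k\le l$, are independent and have the required laws. Let $\varrho_j$ be the last of the first $l$ places at which the two sequences differ, or $0$ if there is none. The $j$th block contributes to the sum in {\bf(C2)} at most
$$D_j=\sum_{k\le\varrho_j}\bigl(H(\omega_{n_{j-1}+k})+H(\omega^{(j)}_k)\bigr)+\sum_{k\le l}H(\omega_k^{(j)})\gamma^{l-k}.$$
This variable is $\cH_j$-measurable. Distinguish the cases $\varrho_j>\eps x$ and $\varrho_j\le\eps x$, with $\eps$ small, and use \eqref{couple} and \eqref{H}. We obtain $\p(D_j>x\,|\,\cH_{j-1})\le Ce^{-cx}$. Successive conditioning gives {\bf(C2)}, so Theorem \ref{main} applies.

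Finally, suppose that $\omega$ has density $\tau_1/\mu$. Then $H(\omega_1)$ still has an exponential moment, and $\vartheta\omega$ has density $u=\cP\tau_1/\mu$ with $\|u\|<\infty$. By \eqref{couple}, we can arrange that $\vartheta^{\varrho+1}\omega=\vartheta^\varrho\omega^*$, where $\omega^*$ has law $\p$. Let $S^*$ and $T_k^*$ be built from $\omega^*$. Lemma \ref{delay} applies to $S(U+t)-S(U)$ with $A=T_{\varrho+1}-U$ and $A^*=T^*_\varrho$; the required exponential moments follow as for $D_j$.
\end{proof}

The second assertion of Corollary \ref{gibbs} covers the invariant measures of towers and suspension flows over $\vartheta$. The standard coding of a hyperbolic system, followed by the passage to observables that depend only on future symbols, changes ergodic sums and integrals by a bounded amount \cite{PP,Young,MN}. Hence \eqref{1} holds for $\R^d$-valued H\"older observables of Axiom A diffeomorphisms and flows, with respect to equilibrium states of H\"older potentials on basic sets. It also holds for such observables of maps modelled by Young towers with exponential tails, for example the collision maps of planar dispersing billiards with finite horizon.

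\end{document}
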